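\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\A{\mathcal A}
\def\H{\mathcal H}
\def\g{\mathfrak g}
\def\Sing{\operatorname{Sing}}
\def\dec{\mathrm{dec}}
\def\proof{\noindent\emph{Proof}. }
\def\qed{\hfill$\Box$\par\vspace{1ex}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Points of high multiplicity on theta divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\A_g$ be the moduli space of complex principally polarized abelian varieties of dimension $g$. Grushevsky and Salvati Manni conjectured that the locus where the gradient of an odd theta function vanishes at the origin is reduced and has pure codimension $g$. This was known for $g\leq 5$, and we prove it for every $g$. More generally, we show that the locus of theta divisors with a point of multiplicity at least $m$ has dimension $\binom{g-m+2}{2}+g-1$, for $m=3$ and all $g\geq 3$, and for every $m$ once $g$ is large. The proofs rest on a result about the geometry of $\A_g$ at infinity: every subvariety of dimension greater than $(g+1)^2/4$ has a degeneration of torus rank exactly one. This bound is sharp for even $g$. The degeneration is found by sending an elliptic factor to the cusp while the complementary factor stays bounded.
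\end{abstract}

\section{Introduction}

A principally polarized abelian variety (ppav) of dimension $g$ is described by a period matrix $\tau$ in the \emph{Siegel upper half space} $\H_g$ of symmetric complex $g\times g$ matrices with positive definite imaginary part. Their moduli space is $\A_g=Sp(2g,\Z)\backslash\H_g$, and we write $\pi:\H_g\to\A_g$ for the projection. To $\varepsilon,\delta\in\{0,1\}^g$ one attaches the \emph{theta function}
$$
\theta[\varepsilon,\delta](\tau,z)=\sum_{\nu\in\Z^g+\varepsilon/2}\exp\big(\pi i\,\nu^{\top}\tau\nu+2\pi i\,\nu^{\top}(z+\delta/2)\big).
$$
The zeros of $\theta:=\theta[0,0]$ form the \emph{theta divisor} $\Theta$. Up to a nowhere vanishing factor, $\theta[\varepsilon,\delta]$ is the translate of $\theta$ by the two-torsion point $(\tau\varepsilon+\delta)/2$. It is even or odd in $z$ according to the parity of $\varepsilon\cdot\delta$.

The singularities of $\Theta$ distinguish many of the interesting subvarieties of $\A_g$. For a single ppav they are restricted by theorems of Koll\'ar \cite{Ko2}, Smith--Varley \cite{SV} and Ein--Lazarsfeld \cite{EL}. Much less is known about the number of moduli on which a given singularity depends. For double points this number was determined by Mumford \cite{Mu2} and Debarre \cite{Deb}. The next case is that of triple points, and the most natural ones occur at odd two-torsion points. For an odd characteristic $[\varepsilon,\delta]$ the \emph{gradient locus} is the analytic subscheme
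$$
I^g[\varepsilon,\delta]:=\Big\{\tau\in\H_g\ \Big|\ \frac{\partial\theta[\varepsilon,\delta]}{\partial z_j}(\tau,0)=0\ \text{ for } 1\leq j\leq g\Big\}.
$$
It is empty for $g\leq2$. For $g=5$ its image in $\A_5$ contains the intermediate Jacobians of cubic threefolds. Grushevsky and Salvati Manni \cite{GSM1} made the following conjecture (see also the survey \cite{GH2}).

\vspace{1ex}
\noindent{\bf Conjecture:} {\em The gradient loci have pure codimension $g$ and are reduced.}
\vspace{1ex}

For $g\leq5$ the loci can be described explicitly, and the conjecture holds \cite{CM}, \cite{GH1}. Grushevsky and Hulek \cite{GH1} computed their class for all $g$ under the assumption that the codimension is $g$. In \cite{GSM2} the codimension is shown to be $g$ locally near the products of $g$ elliptic curves. As far as we know, no case $g\geq6$ of the conjecture has been settled. Our first result proves it in general.

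\begin{theorem}\label{gradient}
For every $g\geq3$ and every odd characteristic, $I^g[\varepsilon,\delta]$ is a reduced complete intersection of pure codimension $g$ in $\H_g$.
\end{theorem}

The statement about the codimension does not depend on the singular point being a torsion point. Let $T_m^g\subset\A_g$ be the locus of ppav whose theta divisor has a point of multiplicity at least $m$, and put
$$
S_m^g:=\{(\tau,z)\in\H_g\times\C^g\mid \theta(\tau,\cdot)\text{ vanishes to order}\geq m\text{ at }z\}.
$$
For $2\leq m\leq g$, the locus $T^g_m$ contains the products of $m-2$ elliptic curves with a ppav that has a vanishing even theta constant. These products form a family of dimension
$$
d(g,m):=\binom{g-m+2}{2}+g-1 .
$$

\begin{theorem}\label{mult}
The equality $\dim T_m^g=\dim S_m^g=d(g,m)$ holds

\textup{(1)} for $m\in\{2,3\}$ and all $g\geq m$, and

\textup{(2)} for every $m\geq4$ and all $g\geq g_0(m)$, where $g_0(m)$ depends only on $m$.
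\end{theorem}

Thus triple points occur in codimension exactly $g$, and for large $g$ quadruple points occur in codimension exactly $2g-2$. The case $m=2$ is the known one \cite{Mu2}, \cite{Deb}. It comes out of the same induction.

The established way to bound such dimensions is to let the ppav degenerate to a $\C^*$-extension of a ppav of dimension $g-1$, where the theta function simplifies \cite{Mu2}, \cite{CvdG}, \cite{GSM1}. The obstacle is that a given component might have no degeneration of this kind. Knowing that the component is not compact is not enough, because all its degenerations could have torus rank two or more. We say that a subvariety of $\A_g$ has a \emph{cusp of rank one} if its closure in the Satake compactification $\A_g\sqcup\A_{g-1}\sqcup\dots\sqcup\A_0$ meets $\A_{g-1}$.

\begin{theorem}\label{cusp}
Every closed irreducible subvariety of $\A_g$ of dimension greater than $(g+1)^2/4$ has a cusp of rank one. For even $g$ there are subvarieties of dimension $\lfloor (g+1)^2/4\rfloor$ without such a cusp.
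\end{theorem}

Our approach resembles the idea with which Ji and Leuzinger \cite{JL} solved the coarse Schottky problem. They found products of elliptic curves in the closure of the Jacobian locus and let the factors go to the cusp, which shows that Jacobians reach every direction at infinity in $\A_g$. Theorem \ref{cusp} says that every large subvariety reaches one particular direction, an edge of the Weyl chamber.

In an arbitrary subvariety there are no curves to pinch, but products with an elliptic curve can still be found up to isogeny. This goes back to Colombo--Pirola \cite{CP} and Izadi \cite{Iz}. We use the version based on the Ax--Schanuel theorem, due to Khelifa--Urbanik \cite{KU} and to Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST}. In \cite{GMST} a moving elliptic factor serves to show that a subvariety is not compact. The new step here is to prevent the complementary factor from degenerating at the same time. For this we use the top Chern class of its Hodge bundle, whose pointwise positivity was also exploited by Keel and Sadun \cite{KS}.

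\section{Subvarieties of Siegel modular varieties}

Throughout, $Z\subset\A_g$ is a closed irreducible subvariety and $\widetilde Z$ is an irreducible component of $\pi^{-1}(Z)$. We write
\begin{equation}\label{block}
\tau=\begin{pmatrix}\tau'&b\\ b^{\top}&t\end{pmatrix},\qquad \tau'\in\H_{g-1},\quad b\in\C^{g-1},\quad t\in\H_1 .
\end{equation}
By reduction theory, $Z$ has a cusp of rank one if and only if $\pi^{-1}(Z)$ contains a sequence along which $\tau'$ converges in $\H_{g-1}$, $b$ converges, and $\operatorname{Im}t\to\infty$. The sequence can then be chosen over any dense Zariski open subset of $Z$.

For $\gamma\in Sp(2g,\Q)$, the \emph{Hecke translate} $Z_\gamma:=\pi(\gamma\widetilde Z)$ is again a closed irreducible subvariety of the same dimension. Hecke correspondences extend to the Satake compactification and preserve its strata. Hence $Z_\gamma$ has a cusp of rank one if and only if $Z$ has one.

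\subsection{The Hodge bundle}

Let $E$ be the Hodge bundle on $\H_h$, with frame $e_j=dz_j$. The cotangent bundle of $\H_h$ is $\operatorname{Sym}^2E$, with $d\tau_{jk}$ corresponding to a multiple of $e_je_k$. Let $c_1,\dots,c_h$ be the Chern forms of the Hodge metric. They are invariant, and $c_1$ is a K\"ahler form.

Let $\overline\A$ be a smooth projective toroidal compactification of the level three cover of $\A_h$. It carries a semi-abelian scheme \cite{FC}. This extends $E$, and we denote the Chern classes of the extension by $\lambda_1,\dots,\lambda_h$.

\begin{lemma}\label{lambda}
Let $F$ be an irreducible smooth projective variety of dimension $f\geq h$, let $\beta:F\to\overline\A$ be a morphism, and put $\lambda(F):=\int_F\beta^*(\lambda_h\lambda_1^{f-h})$.

\textup{(1)} If $\beta(F)$ lies in the boundary, then $\lambda(F)=0$.

\textup{(2)} Otherwise $\lambda(F)$ is the integral of $\beta^*(c_h\wedge c_1^{f-h})$ over the preimage of the interior.

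\textup{(3)} The form $c_h\wedge c_1^{f-h}$ is nonnegative on every complex tangent $f$-plane of $\H_h$. It is positive on every $f$-plane at $iI_h$ on which $d\tau_{11},\dots,d\tau_{1h}$ are linearly independent.
\end{lemma}

\proof
(1) This is well known, see \cite{CMOP}. On a normal finite cover of $F$, the generic fibre of the semi-abelian scheme contains $\mathbb G_m$. This subgroup extends to a subtorus over the whole cover \cite[I.2.9]{FC}. Its Lie algebra is a trivial line subbundle of $\beta^*E^\vee$, so the top Chern class vanishes.

(2) After blowing up we may assume that the preimage of the boundary has normal crossings. Then the Chern forms of the Hodge metric compute the Chern numbers of the extended bundle, by \cite{Mu1} and \cite[\S5]{Ko1}.

(3) By invariance we may work at $iI_h$. There the curvature matrix of $E$ is a positive multiple of $\big(\sum_k d\tau_{jk}\wedge d\bar\tau_{lk}\big)_{j,l}$. For an orbit $K$ of the symmetric group on the tuples $(k_1,\dots,k_h)\in\{1,\dots,h\}^h$, put
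$$
\eta_K=\sum_{(k_1,\dots,k_h)\in K}d\tau_{1k_1}\wedge\dots\wedge d\tau_{hk_h}.
$$
Expanding the determinant gives $c_h=\sum_K a_K\,i^{h^2}\eta_K\wedge\bar\eta_K$ with all $a_K>0$. Each summand, multiplied by $c_1^{f-h}$, is nonnegative on every $f$-plane, and is positive on those where $\eta_K\neq0$. It remains to take $K=\{(1,\dots,1)\}$.
\qed

\subsection{Monodromy}

Let $V=\Q^{2g}$ be the first cohomology of the universal ppav along $\widetilde Z$. Let $G\subset Sp(V)$ be the identity component of the Zariski closure of the monodromy group of the smooth locus of a level cover of $Z$, and let $\g$ be its Lie algebra. We use the following facts \cite{An}, \cite{Mo}.

The group $G$ is semisimple and defined over $\Q$, and $\widetilde Z$ is contained in one orbit of $G(\R)^+$. The complex structure $J$ of $V_\R$ at a point of this orbit satisfies $[J,\g_\R]\subset\g_\R$. The holomorphic tangent space of the orbit is the part $\g^{-1,1}$ of $\g_\C$ that maps $V^{1,0}$ to $V^{0,1}$ and kills $V^{0,1}$. In particular
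\begin{equation}\label{gbound}
\dim Z\leq\dim\g^{-1,1}.
\end{equation}
If $G=Sp(V)$, then a very general point of $Z$ lies in no proper special subvariety of $\A_g$. Since $Sp(V)$ is simple, it then lies in no proper weakly special subvariety of positive dimension either.

We also need the following case of the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite[Theorem 1.1]{MPT}.

\begin{proposition}\label{AS}
Let $\Omega\subset\H_g$ be the intersection of $\H_g$ with an affine subspace of codimension $c$. If an irreducible component $U$ of $\Omega\cap\pi^{-1}(Z)$ has dimension greater than $\dim Z-c$, then $\pi(U)$ is contained in a proper weakly special subvariety of $\A_g$.
\end{proposition}

\section{Elliptic factors and cusps of rank one}

We first give an infinitesimal criterion. The first two rows of $\tau$ have $2g-1$ distinct entries. The first row will be used to split off a moving elliptic curve, and the second to control the remaining factor.

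\begin{proposition}\label{criterion}
Let $g\geq2$. Suppose that at some smooth point of $\pi^{-1}(Z)$ the $2g-1$ functions $\tau_{1j}$ $(j\geq1)$ and $\tau_{2j}$ $(j\geq2)$ have linearly independent differentials on $\pi^{-1}(Z)$. Then $Z$ has a cusp of rank one.
\end{proposition}

\proof
Put $d=\dim Z$, and let $\widetilde Z$ be the component through the given point. The differentials in question span $P\cdot E\subset\operatorname{Sym}^2E$, where $P=\langle e_1,e_2\rangle$. The group $Sp(2g,\R)$ acts transitively on the pairs consisting of a point of $\H_g$ and a plane in the fibre of $E$. So there is $a\in Sp(2g,\R)$ such that $a\widetilde Z$ passes through $iI_g$ and satisfies the hypothesis there.

It follows that $a\widetilde Z$ is transverse at $iI_g$ to the product locus
$$
\H_1\times\H_{g-1}=\{\tau_{12}=\dots=\tau_{1g}=0\},
$$
and that the projection of the intersection to $\H_1$ is a submersion. Its fibre is a submanifold of $\H_{g-1}$ of dimension $f=d-g\geq g-1$, on which $d\tau_{22},\dots,d\tau_{2g}$ are independent. By Lemma \ref{lambda}(3), with $h=g-1$, the form $c_h\wedge c_1^{f-h}$ is positive on this fibre at the given point.

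These conditions are open, and $Sp(2g,\Q)$ is dense in $Sp(2g,\R)$. So they also hold at some point of $\gamma\widetilde Z\cap(\H_1\times\H_{g-1})$ for a rational $\gamma$ near $a$. On a sufficiently deep congruence cover this is a transverse intersection of two algebraic varieties. We obtain an irreducible variety $W\subset\A_1\times\A_{g-1}$ of dimension $f+1$ with the following properties: the product map sends $W$ into $Z_\gamma$, the $j$-invariant of the first factor is not constant on $W$, and on a nonempty open subset of $W$ the form $c_h\wedge c_1^{f-h}$ is positive along the fibres of $j$.

Choose a smooth projective variety $\overline W$, birational to a finite cover of $W$, on which the two projections become morphisms
$$
j:\overline W\to\mathbb P^1,\qquad \beta:\overline W\to\overline\A ,
$$
and such that $j^*(\infty)=\sum a_iD_i$ with smooth irreducible divisors $D_i$. No component of a general fibre of $j$ is mapped into the boundary of $\overline\A$. By Lemma \ref{lambda}(2) and (3), the class $\beta^*(\lambda_h\lambda_1^{f-h})$ therefore has positive degree on a suitable general fibre. All fibres are homologous, so
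$$
\sum a_i\,\lambda(D_i)>0 .
$$
By Lemma \ref{lambda}(1), some $D_i$ is not mapped into the boundary. Approaching a general point of this $D_i$, we find products $E_n\times B_n\in Z_\gamma$ in which the elliptic curves $E_n$ go to the cusp and the $B_n$ converge in $\A_{g-1}$. Hence $Z_\gamma$, and with it $Z$, has a cusp of rank one.
\qed

\begin{proposition}\label{generic}
If $g\geq2$, $G=Sp(V)$ and $\dim Z\geq2g-1$, then $Z$ has a cusp of rank one.
\end{proposition}

\proof
Let $\tau_0$ be a smooth point of $\pi^{-1}(Z)$ over a very general point of $Z$. Let $\phi:\pi^{-1}(Z)\to\C^{2g-1}$ record the first two rows. Suppose that the fibre of $\phi$ had dimension greater than $\dim Z-(2g-1)$ at $\tau_0$. Then this dimension would be positive, and Proposition \ref{AS} would place $\pi(\tau_0)$ on a proper weakly special subvariety of positive dimension. This is impossible. Hence $\phi$ has rank $2g-1$ at some point near $\tau_0$, and Proposition \ref{criterion} applies.
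\qed

\subsection{The proof of Theorem \ref{cusp}}

We argue by induction on $g$. For $g=1$ there is nothing to prove. Let $\dim Z>(g+1)^2/4$. We shall use the inequality
\begin{equation}\label{kl}
\frac{(k+1)^2}{4}+\binom{l+1}{2}\leq\frac{(k+l+1)^2}{4}\qquad(0\leq l\leq k).
\end{equation}

Fix a point of $\widetilde Z$ with complex structure $J$. Write $V_\R$ as an orthogonal sum of subspaces $V_i$ that are irreducible under the joint action of $\g_\R$ and $J$. Let $\dim V_i=2k_i$, let $k=k_1$ be the largest of the $k_i$, and put $l=g-k$. If $k\leq g/2$, then (\ref{gbound}) gives
$$
\dim Z\leq\sum\binom{k_i+1}{2}\leq\frac{g(g+2)}{4},
$$
a contradiction. So $k>l$.

Suppose that $V_1\otimes\C$ is reducible. The commutant on $V_1$ is then $\C$ or the quaternions, with a positive involution, so it contains a skew-adjoint element $I$ with $I^2=-1$. An element of $\g^{-1,1}$ defines a symmetric form on $V_1^{1,0}$, and it commutes with $I$. Hence this form vanishes on both eigenspaces of $I$. Such forms make up a space of dimension at most $k^2/4$. Thus $\dim Z\leq k^2/4+\binom{l+1}{2}$, which contradicts (\ref{kl}).

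So $V_1\otimes\C$ is irreducible under $\g$ and $J$. As $\g$ is semisimple, $J$ differs from an element of $\g_\R$ by an operator that commutes with $\g$ and $J$. By Schur's lemma, $V_1\otimes\C$ is therefore irreducible under $\g$ alone. Its dimension is more than half that of $V$, so it meets each of its Galois conjugates and coincides with them. Hence $V_1$ is defined over $\Q$.

If $l>0$, it follows that some Hecke translate of $Z$ is the image of a subvariety of $\A_k\times\A_l$. By (\ref{kl}), the projection of this subvariety to $\A_l$ has a fibre of dimension greater than $(k+1)^2/4$. By induction that fibre has a cusp of rank one in $\A_k$, and so $Z$ has one in $\A_g$.

Now let $l=0$, so that $V_\C$ is irreducible. Choose a simple factor of $\g_\C$ on which the Hodge grading is not trivial. Write $V_\C=N\otimes M$, where this factor acts on $N$ and the others act on $M$. The grading of $V_\C$ has only two steps, so $N$ has two steps and the grading of $M$ is trivial. Thus $\g^{-1,1}$ lies in the chosen factor, and its dimension is at most $(\dim N)^2/4$. If $\dim M\geq2$, this is at most $g^2/4$, a contradiction.

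So $\g_\C$ is simple. By Satake's classification \cite{Sa}, \cite[1.3.9]{Del}, its irreducible symplectic representation $V_\C$ is one of the following:
\begin{enumerate}
\item the standard representation of a symplectic Lie algebra;
\item an exterior power $\Lambda^p\C^{n+1}$ of $\mathfrak{sl}_{n+1}$, with $1<p<n$ and $\dim\g^{-1,1}=n$;
\item a spin or half-spin representation of $\mathfrak{so}_{n+2}$, with $n\geq9$ and $\dim\g^{-1,1}=n$.
\end{enumerate}
In the last two cases $2n\leq\dim V$, so $\dim Z\leq g\leq(g+1)^2/4$, which is excluded. Hence $G=Sp(V)$. Since $(g+1)^2/4\geq2g-2$, Proposition \ref{generic} gives a cusp of rank one.

Finally let $g$ be even. The ppav with real multiplication by a fixed real quadratic field form subvarieties of dimension $2\binom{g/2+1}{2}=\lfloor(g+1)^2/4\rfloor$. In any degeneration the field acts on the rational character group of the torus part, so the torus rank is even. This proves the last assertion.
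\qed

\section{Degenerations of theta functions}

Let $\Sing_k\Theta$ be the set of points of multiplicity at least $k$ on $\Theta$, where $\Sing_0\Theta$ means the whole ppav. A ppav is \emph{decomposable} if it is a product of two ppav of positive dimension. We use the following results.

\begin{proposition}\label{known}
Let $\Theta$ be the theta divisor of a ppav of dimension $h$.

\textup{(1)} $\dim\Sing_k\Theta\leq h-k$ \textup{\cite[Theorem 17.13]{Ko2}}.

\textup{(2)} If $k\geq2$ and equality holds, the ppav is a product of $k$ ppav \textup{\cite[Corollary 2]{EL}}; for $k=h$ see also \textup{\cite{SV}}.

\textup{(3)} If $h=4$ and the ppav is indecomposable, then $\Sing_3\Theta=\emptyset$ \textup{\cite{CM}}.
\end{proposition}

By the theta transformation formula, $S_m^g$ is preserved by lattice translations and by the modular transformations composed with suitable translations by half periods. We call the images of a subset under these maps its \emph{translates}. The set $S_m^g$ is the preimage of a closed subvariety of the universal ppav over a level cover of $\A_g$. In particular each irreducible component $Y$ of $S_m^g$ projects onto a closed irreducible subvariety of $\A_g$. We say that $Y$ has a cusp of rank one if this subvariety has one.

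Let $g,m\geq2$. Write $\tau$ as in (\ref{block}), let $z=(z',w)$, and put
$$
x=e^{\pi it+2\pi iw},\qquad y=e^{\pi it-2\pi iw},\qquad \vartheta=\theta(\tau',\cdot).
$$
Summing over the last index in the theta series gives
\begin{equation}\label{Psi}
\theta(\tau,z)=\Psi:=\sum_{n\in\Z}x^{n(n+1)/2}\,y^{n(n-1)/2}\,\vartheta(z'+nb).
\end{equation}
The function $\Psi(\tau',b,z',x,y)$ is holomorphic in a neighbourhood of $\{xy=0\}$. The derivative $\partial/\partial w$ becomes $2\pi iD$, where $D=x\partial_x-y\partial_y$ multiplies the $n$-th term by $n$. So where $xy\neq0$, the set $S_m^g$ is defined by
\begin{equation}\label{eqs}
D^j\partial_{z'}^{\alpha}\Psi=0\qquad(j+|\alpha|<m).
\end{equation}

Two auxiliary spaces describe the solutions on $\{xy=0\}$. In both, $p$ and $p'$ are points of the ppav with period matrix $\tau'$, and $\Theta$ is its theta divisor. The first is
$$
Q_k:=\{(\tau',p,p')\mid p\in\Sing_k\Theta,\ p'\in\Sing_m\Theta\}.
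$$
The second is the space $R$ of all $(\tau',p,p',[x_0:x_1])$ such that $p,p'\in\Sing_{m-1}\Theta$ and
$$
x_0\,\partial^\alpha\vartheta(p)+x_1\,\partial^\alpha\vartheta(p')=0\qquad(|\alpha|=m-1).
$$
On $\Sing_{m-1}\Theta$ these derivatives are sections of $L=\mathcal O(\Theta)$. Accordingly $[x_0:x_1]$ is a line in $L_p^{-1}\oplus L_{p'}^{-1}$, and $R$ is an analytic space which is projective over $\H_{g-1}$.

\begin{lemma}\label{limit}
Let $Y$ be an irreducible component of $S_m^g$ with a cusp of rank one. Then near some point of $\{xy=0\}$ the solution set of \textup{(\ref{eqs})} has an irreducible component $\widehat Y$ which, at a general point, coincides with a translate of $Y$. Let $Y'$ be an irreducible component of $\widehat Y\cap\{xy=0\}$. Then $\dim Y'=\dim Y-1$. Moreover, after replacing $(x,y,b)$ by $(y,x,-b)$ if necessary, one of the following holds.

\textup{(I)} On $Y'$ we have $y=0$ and $x\not\equiv0$, and $(\tau',z',z'+b,[1:x])\in R$.

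\textup{(II)} On $Y'$ we have $x=y=0$, and $(\tau',z'+b,z')\in Q_{m-2}$.
\end{lemma}

\proof
Choose points $(\tau,z)$ on translates of $Y$, each lying on only one component of $S_m^g$, such that $\tau'$ and $b$ converge and $\operatorname{Im}t\to\infty$. After lattice translations, $z=\tau u+v$ with $u,v\in[-\frac12,\frac12]^g$. Then $z'$ is bounded and $|\operatorname{Im}w|\leq\frac12\operatorname{Im}t+O(1)$, so $x$ and $y$ are bounded. A subsequence therefore converges to a point with $xy=0$. Near that point the solution set of (\ref{eqs}) has finitely many components, and we let $\widehat Y$ be one that contains infinitely many of our points. The function $xy$ vanishes somewhere on $\widehat Y$ but not identically, which gives the dimension of $Y'$.

The substitution $(x,y,b)\mapsto(y,x,-b)$ preserves $\Psi$, so we may assume $y=0$ on $Y'$. For $y=0$ we have
\begin{equation}\label{y0}
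\Psi=\vartheta(z')+x\vartheta(z'+b),\qquad D^j\Psi=x\vartheta(z'+b)\quad(j\geq1).
\end{equation}
If $x\not\equiv0$ on $Y'$, the equations (\ref{eqs}) give (I).

If $x=y=0$ on $Y'$, they give $z'\in\Sing_m\Theta$. The operator $D(D+1)/2$ kills the terms $n=0,-1$ of (\ref{Psi}), and all the other terms are divisible by $x$. Hence $\Phi:=D(D+1)\Psi/2x$ is holomorphic, and it equals $\vartheta(z'+b)$ at $x=y=0$. Since $x\not\equiv 0$ on $\widehat Y$, the functions $\partial_{z'}^\alpha\Phi$ with $|\alpha|<m-2$ vanish on $\widehat Y$. So $z'+b\in\Sing_{m-2}\Theta$ on $Y'$, which is (II).
\qed

\begin{lemma}\label{dichotomy}
Let $R_0$ be an irreducible component of $R$ that is not contained in $\{x_0x_1=0\}$. Then either the projection $R_0\to S_{m-1}^{g-1}$ to $(\tau',p)$ is generically finite onto its image, or $R_0\cap\{x_0=0\}$ is a nonempty subset of $Q_{m-1}$ of dimension $\dim R_0-1$.
\end{lemma}

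\proof
If the projection is not generically finite, a point with $x_0x_1\neq0$ lies on a complete irreducible curve $\Gamma\subset R_0$ on which $\tau'$ and $p$ are constant. If $p'$ is constant as well, then $\Gamma$ is a whole $\mathbb P^1$ and meets $\{x_0=0\}$. Otherwise $x_1/x_0$ is a nonzero meromorphic section on $\Gamma$ of $L_p\otimes L_{p'}^{-1}$. This bundle has negative degree because $L$ is ample, so the section has a pole. In both cases $R_0$ meets the divisor $\{x_0=0\}$. On this divisor the equations of $R$ say that $p'\in\Sing_m\Theta$.
\qed

The two lemmas show that a component $Y$ of $S_m^g$ with a cusp of rank one satisfies
\begin{equation}\label{three}
\dim Y\leq\max\big\{\dim S_{m-1}^{g-1}+1,\ \dim Q_{m-2}+1,\ \dim Q_{m-1}+2\big\}.
\end{equation}

\section{The dimension of the multiplicity loci}

For $0\leq m\leq g$ we define the \emph{excess}
$$
e(g,m):=\dim S_m^g-d(g,m).
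$$
For $m>g$ the set $S_m^g$ is empty, and we put $e(g,m)=-\infty$. Directly from the definitions, $e(g,0)=-g$ and $e(g,1)=0$. Proposition \ref{known}(2) gives $e(g,g)=0$. Let $e^{\dec}(g,m)$ be defined in the same way as $e(g,m)$, using only the part of $S_m^g$ over decomposable ppav.

Multiplicities add in products. So this part of $S_m^g$ is the union of the translates of the sets $S_{m_1}^{g_1}\times S_{m_2}^{g_2}$ with $g_1+g_2=g$, $m_1+m_2=m$, $g_i\geq1$ and $0\leq m_i\leq g_i$. With $r_i=g_i-m_i$ one has $d(g,m)=d(g_1,m_1)+d(g_2,m_2)+r_1r_2$. Therefore
\begin{equation}\label{dec}
e^{\dec}(g,m)=\max\big\{e(g_1,m_1)+e(g_2,m_2)-r_1r_2\big\}.
\end{equation}

\begin{lemma}\label{step}
Let $2\leq m\leq g-1$, and let $Y$ be a component of $S_m^g$ with a cusp of rank one. Then
$$
\dim Y-d(g,m)\leq\max\{e(g-1,m-1),\ e(g-1,m)\}.
$$
If $m\geq4$, then moreover
$$
\dim Y-d(g,m)\leq\max\{e(g-1,m-1),\ e^{\dec}(g-1,m),\ e(g-1,m)-1\}.
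$$
\end{lemma}

\proof
We have $d(g,m)=d(g-1,m-1)+1=d(g-1,m)+g-m+2$. By Proposition \ref{known}(1), the fibres of the projection of $Q_k$ to $(\tau',p')\in S_m^{g-1}$ have dimension at most $g-1-k$. Inserting this in (\ref{three}) gives the first inequality. If $m\geq4$, only values $k\geq2$ occur. By Proposition \ref{known}(2), the fibres over indecomposable ppav then have dimension at most $g-2-k$. This gives the second inequality.
\qed

\subsection{The proof of Theorem \ref{mult}}

The products described in the introduction give $d(g,m)\leq\dim T_m^g\leq\dim S_m^g$. So we have to show that $e(g,m)\leq0$.

Let $Y$ be a component of $S_m^g$ whose general ppav is indecomposable, where $m\geq2$, and let $Z\subset\A_g$ be its image. By Proposition \ref{known}, we have $m\leq g-1$ and
\begin{equation}\label{dimZ}
\dim Z\geq\dim Y-(g-m-1)=\binom{g-m+2}{2}+m+\big(\dim Y-d(g,m)\big).
\end{equation}

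(1) Let $m\in\{2,3\}$. We use induction on $g$. By (\ref{dec}) we have $e^{\dec}(g,m)\leq0$. So a component $Y$ with $\dim Y>d(g,m)$ would have an indecomposable general member. By (\ref{dimZ}), its image would have dimension at least $\binom g2+3$ if $m=2$, and at least $\binom{g-1}{2}+4$ if $m=3$. These numbers exceed $(g+1)^2/4$ by $(g^2-4g+11)/4$ and $(g^2-8g+19)/4$ respectively, and both differences are positive. By Theorem \ref{cusp}, $Y$ has a cusp of rank one. Now Lemma \ref{step} gives $\dim Y\leq d(g,m)$, a contradiction.

(2) We use induction on $m$. Fix $m\geq4$. For each $m'<m$ we know that $e(g,m')\leq0$ for large $g$. In particular there is a constant $C$ with $e(g,m')\leq C$ for all $g$ and all $m'<m$. We make three observations, each valid for large $g$.

(a) The terms of (\ref{dec}) with $m_1,m_2\geq1$ are at most $0$. Indeed, let $g_1\geq g_2$. Then $e(g_1,m_1)\leq0$ and $r_1\geq C$. Moreover, either $r_2=0$ and $e(g_2,m_2)=0$, or $r_1r_2\geq C$.

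(b) A term of (\ref{dec}) with $m_2=0$ equals $e(g_1,m)-(r_1+1)g_2$. Since the positive integers $r_1+1$ and $g_2$ have sum $g-m+1$, this term is at most $e(g_1,m)-(g-m)$. The case $m_1=0$ is symmetric.

(c) Every component with $\dim Y>d(g,m)$ and indecomposable general member has a cusp of rank one. This follows from (\ref{dimZ}) and Theorem \ref{cusp}.

Together with the first inequality of Lemma \ref{step}, these show that for large $g$ the number $e(g,m)$ is at most the maximum of $0$ and the $e(g',m)$ with $g'<g$. Hence $e(g,m)$ is bounded above independently of $g$. Then (a) and (b) give $e^{\dec}(g,m)\leq0$ for large $g$. The second inequality of Lemma \ref{step} now yields
$$
e(g,m)\leq\max\{0,\ e(g-1,m)-1\}
$$
for all large $g$. So $e(g,m)\leq0$ from some point on.
\qed

\section{The gradient loci}

To prove reducedness we degenerate every component and check that its equations have independent differentials at a boundary point. Components that consist of products are covered by the following observation.

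\begin{lemma}\label{products}
Let $m\in\{2,3\}$, and let $Y$ be a component of $S_m^g$ of dimension $d(g,m)$ whose general ppav is decomposable. Then $Y$ has a cusp of rank one.
\end{lemma}

\proof
By Theorem \ref{mult}(1) and (\ref{dec}), $Y$ is a translate of a product of components of maximal dimension of $S_{m_1}^{g_1}$ and $S_{m_2}^{g_2}$, with $r_1r_2=0$. Say $r_1=0$. By Proposition \ref{known}(2), the first factor then runs through all products of $g_1$ elliptic curves. Send one of them to the cusp and keep everything else fixed.
\qed

The singular locus of the universal theta divisor appears in the boundary of the gradient loci. Its components were studied by Debarre \cite{Deb}. We need its scheme structure, and we include a proof of the relevant fact.

\begin{proposition}\label{double}
For $g\geq2$, the equations $\theta=\partial\theta/\partial z_1=\dots=\partial\theta/\partial z_g=0$ define $S_2^g$ as a reduced complete intersection of pure dimension $\binom{g+1}{2}-1$.
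\end{proposition}

\proof
There are $g+1$ equations, so the dimension is pure by Theorem \ref{mult}(1). A complete intersection is reduced if it is generically reduced. It therefore suffices to find, on each component $Y$, a point where the equations have independent differentials. We use induction on $g$, noting that $S_2^1$ is empty.

The component $Y$ has a cusp of rank one. If its general member is decomposable, this is Lemma \ref{products}. Otherwise it follows from Theorem \ref{cusp}, because (\ref{dimZ}) gives $\dim Z\geq\binom g2+2>(g+1)^2/4$. Take $\widehat Y$ and $Y'$ as in Lemma \ref{limit}, so that $\dim Y'=\binom g2+g-2$. As independence is an open condition, it is enough to find a point of $Y'$ where $\Psi$, $\partial_{z'}\Psi$ and $D\Psi$ have independent differentials.

In case (II), $Y'$ lies in $Q_0$, which has the same dimension. So $Y'$ has a point where $\vartheta(z'+b)\neq0$ and where, by induction, the equations of $S_2^{g-1}$ have independent differentials at $(\tau',z')$. At this point the differentials of $\Psi$ and $\partial_{z'}\Psi$ are independent modulo $dx$ and $dy$, while
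$$
d(D\Psi)=\vartheta(z'+b)\,dx-\vartheta(z'-b)\,dy\neq0 .
$$
This settles case (II).

In case (I) we restrict to $y=0$. By (\ref{y0}), for $x\neq0$ our equations generate the same ideal as
\begin{equation}\label{Req}
\vartheta(p)=\vartheta(p')=0,\qquad x_0\nabla\vartheta(p)+x_1\nabla\vartheta(p')=0,
\end{equation}
where $p=z'$, $p'=z'+b$ and $[x_0:x_1]=[1:x]$. These $g+1$ equations define $R$. Let $R_0$ be a component of $R$ that contains $Y'$. It is enough to find one point of $R_0$ where the equations (\ref{Req}) have independent differentials. For then they are independent at a general point of $R_0$, we have $\dim R_0=\binom g2+g-2=\dim Y'$, and so they are independent at a general point of $Y'$. We follow the two cases of Lemma \ref{dichotomy}.

Suppose that $R_0\to S_1^{g-1}$ is generically finite. The target has pure dimension $\binom g2+g-2\leq\dim R_0$. So at a general point of $R_0$, the period matrix $\tau'$ is general and $p$ is a general point of $\Theta$. The Gauss map of an irreducible theta divisor is generically finite. Hence $\nabla\vartheta(p)\neq0$, and the Hessian $H$ of $\vartheta$ at $p$ is nondegenerate on $T_p\Theta$. Also $\nabla\vartheta(p')$ is a nonzero multiple of $\nabla\vartheta(p)$. Suppose that
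$$
a\,\vartheta(p)+a'\,\vartheta(p')+\partial_v\vartheta(p)+x\,\partial_v\vartheta(p')
$$
has zero differential, where $a,a'\in\C$ and $v\in\C^{g-1}$. Differentiating in $x$ gives $v\in T_p\Theta$. Differentiating in $p$ gives $a\nabla\vartheta(p)+Hv=0$, so $v=0$ and $a=0$. Differentiating in $p'$ then gives $a'=0$, as required.

In the other case, $R_0\cap\{x_0=0\}$ is a subset of $Q_1$ of dimension at least $\binom g2+g-3=\dim Q_1$. So it contains a point where $\nabla\vartheta(p)\neq0$ and where the equations of $S_2^{g-1}$ have independent differentials at $(\tau',p')$. Put $x_1=1$. Modulo $dx_0$, the differentials of $\vartheta(p')$ and $x_0\nabla\vartheta(p)+\nabla\vartheta(p')$ are those of the equations of $S_2^{g-1}$, and they do not involve $dp$. The differential of $\vartheta(p)$ does involve $dp$. So all $g+1$ differentials are independent.
\qed

\subsection{The proof of Theorem \ref{gradient}}

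An odd function with vanishing gradient vanishes to order at least three. So the map $\tau\mapsto(\tau,(\tau\varepsilon+\delta)/2)$ embeds the set $I^g[\varepsilon,\delta]$ in $S_3^g$. By Theorem \ref{mult}(1) it has dimension at most $d(g,3)=\binom g2$, that is, codimension at least $g$. As it is defined by $g$ equations, it is a complete intersection of pure codimension $g$.

We prove by induction on $g$ that it is generically reduced, and hence reduced. The induction starts with the empty loci for $g\leq2$. Let $\widetilde Z$ be an irreducible component and $Z$ its image in $\A_g$. Then $Z$ has a cusp of rank one. For $g\geq5$ this follows from Theorem \ref{cusp}, since $\binom g2>(g+1)^2/4$. For $g=3,4$ all members of $Z$ are decomposable by Proposition \ref{known}, and Lemma \ref{products} applies.

The modular group permutes the schemes $I^g[\varepsilon,\delta]$. So, after changing the odd characteristic, we may choose a sequence in $I^g[\varepsilon,\delta]$ along which $\tau'$ and $b$ converge and $s:=e^{\pi it}\to0$, and whose points lie on modular translates of $\widetilde Z$ and on no other component. Let $[\varepsilon',\delta']$ consist of the first $g-1$ entries of the characteristic, and put $\varphi=\theta[\varepsilon',\delta'](\tau',\cdot)$. Then
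$$
\theta[\varepsilon,\delta](\tau,z)=\sum_{\nu\in\Z+\varepsilon_g/2}s^{\nu^2}\,e^{2\pi i\nu(w+\delta_g/2)}\,\varphi(z'+\nu b).
$$
As in \cite{GSM1} and \cite{GH1}, we divide each of the $g$ equations by its leading power of $s$. This gives holomorphic functions of $(\tau',b,s)$ near $s=0$. Their restrictions to $s=0$ are as follows.

If $\varepsilon_g=0$, then $\varphi$ is odd. At $z=0$ the $z'$-gradient is $\nabla\varphi(0)+O(s)$, and the $w$-derivative is $\pm4\pi i\,s\,(\varphi(b)+O(s^3))$. The boundary equations are therefore
$$
\nabla\varphi(0)=0,\qquad\varphi(b)=0 .
$$
They define the theta divisor over $I^{g-1}[\varepsilon',\delta']$. This scheme has pure dimension $\binom{g-1}{2}+g-2=\binom g2-1$. It is generically reduced, by the induction hypothesis and because theta divisors are reduced.

If $\varepsilon_g=1$, then the oddness of $[\varepsilon,\delta]$ gives
$$
\theta[\varepsilon,\delta]=i^{\delta_g}s^{1/4}\Big(e^{\pi iw}\varphi(b/2+z')-e^{-\pi iw}\varphi(b/2-z')+O(s^2)\Big).
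$$
The boundary equations are therefore
$$
\nabla\varphi(b/2)=0,\qquad\varphi(b/2)=0 .
$$
They define a scheme isomorphic to $S_2^{g-1}$. By Proposition \ref{double}, it too is reduced of pure dimension $\binom g2-1$.

In either case, let $\widehat Z$ be a local irreducible component of the zero set of our $g$ functions that contains infinitely many points of the sequence. It has dimension $\binom g2$, so $\widehat Z\cap\{s=0\}$ has dimension $\binom g2-1$ and contains a nonempty open subset of the boundary scheme. It thus contains a point where the $g$ functions have independent differentials. They are then independent at a general point of $\widehat Z$, and so the equations of the gradient locus are independent at a general point of $\widetilde Z$.
\qed

\section{Remarks on cycle classes and higher multiplicities}

On a suitable level cover, the gradient of an odd theta function is a section of $E\otimes(\det E)^{1/2}$. By Theorem \ref{gradient}, its zero set with the reduced structure represents the top Chern class of this bundle. Count each component of the image of the gradient loci in $\A_g$ with the number of singular odd two-torsion points on its general member. The formula of Grushevsky and Hulek \cite{GH1} for the rational class of this cycle on the moduli stack,
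$$
2^{g-1}(2^g-1)\sum_{i=0}^g\lambda_{g-i}\Big(\frac{\lambda_1}{2}\Big)^i ,
$$
then holds for every $g\geq3$ without further assumptions.

We expect that $\dim T_m^g=d(g,m)$ for all $2\leq m\leq g$, but for $m\geq4$ we have proved this only for large $g$. The recursions (\ref{dec}) and (\ref{three}) hold without restriction. They show that in a counterexample with minimal $g$, a component of excess dimension has an indecomposable general member and no cusp of rank one. By Theorem \ref{cusp}, its image in $\A_g$ then has dimension at most $(g+1)^2/4$. Since that theorem is sharp for even $g$, excluding such components will require an additional argument.

\end{document}
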